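# Cantor attractors of positive measure for asymmetric unimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every pair of distinct one-sided critical orders, we construct a unimodal map with non-positive Schwarzian derivative which is not ergodic and whose attractor is a Cantor set of positive Lebesgue measure. When the orders are far apart, the map can be chosen to be Collet–Eckmann and to have no absolutely continuous invariant probability measure.

## 1. Introduction

The classification of interval maps has a topological part and a metric part. The topological part rests on the absence of wandering intervals. Guckenheimer [G] proved this for unimodal maps with negative Schwarzian derivative and a non-degenerate critical point, and it was later extended to smooth maps with non-flat critical points [MMS, SV].

For a unimodal map $f$ with negative Schwarzian derivative, a non-flat critical point $c$ and no periodic attractor, the metric part rests on three theorems.

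- The map is ergodic with respect to Lebesgue measure (Blokh and Lyubich [BL]).
- A Cantor attractor has Lebesgue measure zero (Martens [M]). This includes the wild attractors of Bruin, Keller, Nowicki and van Strien [BKNS].
- If $|Df^n(f(c))|$ grows exponentially, then $f$ has an absolutely continuous invariant probability measure, or *acip* (Collet and Eckmann [CE]). Much slower growth suffices [NS], even $|Df^n(f(c))|\to\infty$ [BRSS].

All these results assume that $c$ has the same order on both sides. We say that a unimodal map has *orders* $(\alpha,\beta)$ if it is smooth with non-zero derivative off $c$ and, up to smooth changes of coordinates on each side, equals $|x|^\alpha$ to the left of $c$ and $x^\beta$ to the right. After a reflection we may assume $\alpha\le\beta$. The basic example is

$$
f_t(x)=\begin{cases}t-2|x|^\alpha,&x\le 0,\\ t-2x^\beta,&x\ge 0.\end{cases}\tag{1.1}
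$$

Kozlovski and van Strien [KS] asked how much of the theory survives when $\alpha<\beta$. They showed that the usual real bounds fail, and they expected that wild attractors do not exist for $1<\alpha<\beta$. Brandão, Palis and Pinheiro [BPP] proved finiteness of attractors without symmetry, by a method that bypasses ergodicity. Cui and Ding [CD] obtained an acip from a growth condition together with a condition on the recurrence of $c$. Olivares-Vinales and Shen [OS] then settled the topological part: a $C^2$ unimodal map with any orders $\alpha,\beta\ge1$ has no wandering interval.

We show that the metric part does not survive.

**Main Theorem.** *Let $1\le\alpha<\beta$ and $N\ge1$. There is a topologically exact unimodal map $f:I\to I$ with orders $(\alpha,\beta)$ and Schwarzian derivative $Sf\le0$ (strictly negative if $\alpha>1$) such that:*

1. *$\Lambda=\omega(c)$ is a Cantor set of positive Lebesgue measure, and $\omega(x)=\Lambda$ for almost every $x$;*
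2. *there are $N$ pairwise disjoint Borel sets $X_i=f^{-1}(X_i)$ of positive measure;*
3. *$|Df^n(f(c))|\ge\exp(n^\nu)$ for some $\nu>0$ and all large $n$.*

*If $\beta\ge(\alpha+2)(4\alpha+13)^{N+1}$, then $f$ can be taken in the family (1.1), and in addition:*

4. *$|Df^n(f(c))|$ grows exponentially, and the empirical measures of almost every point converge to the Dirac mass at a repelling fixed point. In particular, $f$ has no acip.*

Thus the theorems of Blokh–Lyubich and Martens fail for every pair of distinct orders, and wild attractors exist for every such pair. The Collet–Eckmann theorem fails for orders far apart, so the recurrence condition in [CD] cannot be omitted.

The same construction shows that the theorem of [OS] needs the exact power law, even under negative Schwarzian derivative.

**Theorem 2.** *Let $1\le\alpha<\beta$. There is a unimodal map with a wandering interval which is $C^\infty$ off its turning point $0$, has $Sf\le0$ (strictly negative if $\alpha>1$), and satisfies*

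$$f(0)-f(x)=2|x|^\alpha\quad(x<0),\qquad f(0)-f(x)=x^{\beta+o(1)}\quad(x\downarrow0).$$

*It is of class $C^k$ for every integer $k<\alpha$.*

Here is the mechanism. Suppose that an interval away from $0$ is mapped onto $[-R,R]$ with bounded distortion and derivative about $R$. By moving the parameter, we send the critical orbit through this interval to a point $-R'$ with $R'\ll R$. If its derivative on entering is about $R^{-\beta}R'/R$, this creates an interval of the same kind for $R'$. To steer the orbit away from $-R'$, that derivative must exceed $R'^{-\alpha}$. When $\alpha<\beta$, both requirements can be met with $R'=R^\lambda$ and $\lambda>1$. We use the resulting intervals to carry a set of positive measure towards $0$.

Building a map as a limit of maps whose critical orbit lands on a repelling fixed point is a familiar technique, used for instance by Hofbauer and Keller [HK]. Our passage from the critical orbit to typical orbits in (4) also follows their idea. The distortion sums of §3.1 are those used by Tsujii [T] and Shen [S].

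## 2. Proof of the Main Theorem

This section reduces the theorem to three lemmas, which are proved in §3.

Put $r=N+1$. For $L\ge1$ and small $\varepsilon>0$, let

$$
f_t=t-\varphi,\qquad \varphi(x)=\begin{cases}2|x|^\alpha,&x\le0,\\ 2\big((x^\beta+\varepsilon)^L-\varepsilon^L\big),&x\ge0.\end{cases}
$$

The turning point is $0$, the critical value is $t$, and the orders are $(\alpha,\beta)$. We have $Sf_t<0$ off $0$, except that the left branch is affine if $\alpha=1$. For $L=1$ this is (1.1).

Put $\sigma=(\beta-\alpha)/(\beta L-\alpha)$. We choose $L$, $\lambda>1$ and $\gamma$ so that

$$
\gamma\lambda^r=\beta,\qquad \frac\gamma\lambda<\alpha<\gamma-1+\frac{1-\sigma}\lambda.\tag{2.1}
$$

**Case 1: any $\alpha<\beta$.** Take $\gamma=\alpha+2(\lambda-1)/(\lambda+1)$. The equation $\gamma\lambda^r=\beta$ has a solution $\lambda>1$ because $\beta>\alpha$. Then $\gamma/\lambda<\alpha<\gamma-1+1/\lambda$, so (2.1) holds for large $L$.

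**Case 2: $\beta\ge(\alpha+2)(4\alpha+13)^r$.** Take $L=1$ and $\gamma=\alpha+2$. Then $\lambda\ge4\gamma+5$.

In both cases $\gamma>\alpha$. Fix $\delta>0$ with

$$
(1+3\delta)\frac\gamma\lambda<\alpha,\qquad(1+3\delta)\alpha<\gamma-1+\frac{1-\sigma}\lambda.\tag{2.2}
$$

Set

$$
\rho=\varepsilon^{1/\beta},\quad P=\sigma^{-1}\log(1/\rho),\quad\Gamma=(1-\sigma)P,\quad P_j=\lambda^jP,\quad b_j=\gamma P_j=\beta P_{j-r}.
$$

Unless stated otherwise, the constants $c,C>0$ and those implicit in $O(\cdot)$, $\lesssim$, $\asymp$ are independent of $\varepsilon$ and of all indices. We take $\varepsilon$ small, that is, $P$ large.

The *depth* and the *level* of $x\ne0$ are

$$d(x)=\Gamma-\log|x|,\qquad \ell(x)=\alpha\Gamma-\log\varphi(x).$$

On $(0,\rho]$ we have $d\ge P$ and $\varphi(x)\asymp\varepsilon^{L-1}x^\beta$. By the choice of $\Gamma$,

$$
\ell=\alpha d+O(1)\ \text{ on }(-\infty,0),\qquad \ell=\beta d+O(1)\ \text{ on }(0,\rho].\tag{2.3}
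$$

In §3 we construct a parameter $t$ for which $f=f_t$ preserves $I=[f(t),t]$, satisfies $f(x)>x$ on $[f(t),0]$, has a repelling fixed point $p>0$, and satisfies Lemmas A, B and C.

**Lemma A.** *There are $j_0$ and numbers $h_j\in[\delta P_j/3,\delta P_j]$, $j\ge j_0$, such that the intervals*

$$T_j=\{x>0:\ P_j+j^2\le d(x)\le P_j+j^2+h_j\}$$

*have the following property. Each $T_j$ contains $n_j$ disjoint compact intervals, each mapped diffeomorphically onto $T_{j+N}$ by some iterate $F=f^m$, and*

- *(a) $n_jh_{j+N}\ge\beta h_j-Cj^2$;*
- *(b) $|xF'(x)/F(x)-\beta|\le Ce^{-j^2}$ on these intervals;*
- *(c) $\ell(f^i(x))<\ell(x)$ for $x$ in these intervals and $0<i<m$.*

The $T_j$ are pairwise disjoint, by (2.2). Let $K_j$ be the compact set of points of $T_j$ at which all iterates of $F$ are defined.

**Lemma B.** *The orbit of $t$ avoids $0$ and accumulates at $0$. Its closure $\Lambda=\omega(0)$ is a proper subset of $I$ and contains every $K_j$. Moreover, $0$ is accumulated by points that land on $p$ without passing through $0$.*

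**Lemma C.** *There is $\nu>0$ such that $|Df^n(t)|\ge\exp(n^\nu)$ for all large $n$. In Case 2, $|Df^n(t)|$ grows exponentially and $\#\{i<n:f^i(t)<0\}=o(n)$.*

Besides [OS], we use three classical facts about unimodal maps with $Sf\le0$; see [MS].

- *Singer's theorem.* A non-repelling cycle that passes through a branch with $Sf<0$ attracts the turning point or an endpoint of the interval.
- *Koebe principle.* If $f^n$ maps an interval diffeomorphically onto $U$, its distortion on the preimage of the middle half of $U$ is bounded by a universal constant.
- *Mañé's theorem.* If all cycles are hyperbolic repelling, almost every orbit accumulates at the turning point.

**Completion of the proof of the Main Theorem.** By Singer's theorem and Lemma B, all cycles in $I$ are hyperbolic repelling. By [OS] there is no wandering interval. Hence there is no *homterval*: every interval has an iterate containing $0$ in its interior.

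By Lemma B, a further iterate contains a neighbourhood $U$ of $p$ with $f(U)\supset U$. The iterates of $U$ increase and eventually contain $0$, $t$ and $f(t)$. So $f$ is topologically exact. It follows that $\Lambda$ is nowhere dense. It is perfect because $0$ is recurrent and not periodic.

*Proof of (1).* In the coordinate $d$, the derivative of $F$ is $xF'(x)/F(x)$. Write $j_i=j+iN$. The domain of $F^n$ in $T_j$ consists of $\prod_{i<n}n_{j_i}$ intervals, each mapped onto $T_{j_n}$. By (a) and (b), their total $d$-length is at least

$$
h_j\prod_{i<n}\frac{1-Cj_i^2/h_{j_i}}{1+Ce^{-j_i^2}}.
$$

This is bounded away from zero, since $h_j\asymp\lambda^jP$. Hence $|K_j|>0$ and $|\Lambda|>0$.

Let $H_n(x)$ be the maximal interval of monotonicity of $f^n$ containing $x$, and put $\kappa_n(x)=\operatorname{dist}(f^n(x),\partial f^n(H_n(x)))$. We claim that

$$
\kappa_n(x)\to0\quad\text{for almost every }x.\tag{2.4}
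$$

For $\kappa>0$, the set $E=\{\limsup\kappa_n>\kappa\}$ is forward invariant. Let $X$ be a forward invariant measurable set with $|X\cap E|>0$, and let $x$ be a density point of $X\cap E$ lying in $E$. By the Koebe principle, a fixed interval $U$ has infinitely many pullbacks containing $x$ with bounded distortion. They shrink to $x$, as there are no homtervals. So $X$ has full measure in $U$, and by exactness in $I$.

If $|E|>0$, apply this first to $X=E$ and then to $X=\Lambda$. We get that $\Lambda$ has full measure, which is impossible for a closed proper subset. This proves (2.4).

The endpoints of $f^n(H_n(x))$ lie on the critical orbit, so $\omega(x)\subset\Lambda$ almost everywhere. Mañé's theorem gives $0\in\omega(x)$ almost everywhere, and hence equality.

*Proof of (2).* For $0\le i<N$, let $X_i=\bigcup_{m,n\ge0}f^{-m}(f^n(K_{j_0+i}))$. Call a point of an orbit a *record* if its level exceeds that of all earlier points. By (c), the records of the orbit of $x\in K_j$ are exactly the points $F^n(x)\in T_{j+nN}$, and their levels tend to infinity. Two such orbits with a common tail share all but finitely many records. Since the $T_j$ are disjoint, so are the $X_i$.

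*Proof of (3) and (4).* The growth statements are in Lemma C. It remains to find the empirical measures in Case 2. The *itinerary* of a point is the sequence of signs along its orbit.

Let $x$ be an interior point of $I$ whose orbit avoids $0$ and satisfies (2.4). Given $\eta>0$, choose $l>1/\eta$ such that every initial segment of length at least $l$ of the itinerary of $t$ has a proportion at most $\eta$ of minus signs.

For large $n$, both endpoints of $H_n(x)$ are precritical. So the endpoint of $f^n(H_n(x))$ nearest to $f^n(x)$ is a point $f^j(t)$ such that the signs of the orbit of $x$ at times $n-j,\dots,n-1$ are the first $j$ signs of the orbit of $t$. If $j<l$, then (2.4) and continuity show that this agreement continues up to time $n+l$, for large $n$.

In either case, $n$ lies in an interval of times contained in $[0,n+l]$ in which the proportion of minus signs is at most $2\eta$. A finite cover by intervals has a subcover of multiplicity at most two. Hence minus signs have upper frequency at most $4\eta$ along the orbit of $x$, and so they have frequency zero.

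The points whose itinerary begins with $k$ plus signs form an interval, which shrinks to $p$ as $k\to\infty$. Thus the empirical measures of $x$ converge to the Dirac mass at $p$. By Birkhoff's theorem there is no acip. ∎

## 3. Proof of Lemmas

### 3.1. Distortion in phase and parameter

For all $x\ne0$ and all $\varepsilon$,

$$
1\le\frac{x\varphi'(x)}{\varphi(x)}\le\beta L,\qquad\Big|\frac{x\varphi''(x)}{\varphi'(x)}\Big|\le\beta L.\tag{3.1}
$$

For an orbit $x_j=f_t^j(x)$ that avoids $0$ before time $m$, put

$$
D_j(x)=|Df_t^j(x)|,\qquad A_m(x)=\sum_{j=0}^{m-1}\frac{D_j(x)}{|x_j|},\qquad S_m(x)=\sum_{j=1}^m\frac1{D_j(x)}.
$$

We shall repeatedly use the identities

$$A_{m+n}(x)=A_m(x)+D_m(x)A_n(x_m),\qquad S_{m+n}(x)=S_m(x)+S_n(x_m)/D_m(x).$$

Let $\eta_0=1/(8\beta L)$.

**Lemma 3.1.** *Let $y_j=f_s^j(y)$ and $\omega=|y-x|+S_m(x)|s-t|$. Suppose that $\zeta:=A_m(x)\,\omega\le\eta_0$. Then for $j\le m$,*

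$$|y_j-x_j|\le2D_j(x)\,\omega,\qquad\Big|\log\frac{Df_s^j(y)}{Df_t^j(x)}\Big|\le4\beta L\zeta,$$

*and $|y_j/x_j-1|\le2\zeta$ for $j<m$. In particular, $D_j$, $A_m$ and $S_m$ change by bounded factors.*

*Proof.* Assume the first inequality up to a time $j<m$. For $i\le j$ we get $|y_i/x_i-1|\le2\zeta$. By (3.1), $\log|\varphi'|$ varies by at most $4\beta L\omega D_i/|x_i|$ between $x_i$ and $y_i$. These variations sum to at most $4\beta L\zeta<\log2$. Since

$$y_{i+1}-x_{i+1}=-\varphi'(x_i')(y_i-x_i)+(s-t)$$

with $x_i'$ between $x_i$ and $y_i$, the first two inequalities follow at time $j+1$. ∎

Write $\xi_m(s)=f_s^m(s)$. When $D_m$, $A_m$ or $S_m$ is evaluated at a parameter $s$, we mean the orbit of the point $s$ under $f_s$. By induction,

$$
\xi_m'(s)=Df_s^m(s)\sum_{j=0}^m\frac1{Df_s^j(s)}.\tag{3.2}
$$

### 3.2. The starting parameter

First let $\varepsilon=0$ and $t=1$. Then $f_1$ maps $[-1,1]$ onto itself, and $0$ lands on the repelling fixed point $-1$. By Singer's theorem and [OS], the positive fixed point $p$ is repelling and there are no homtervals. So every neighbourhood of $p$ has an iterate equal to $[-1,1]$.

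Hence there are points $u_*$ and $q$ close to $p$ such that $u_*$ lands on $0$, and $q$ lands on the negative preimage of $p$ without passing through $0$. These points persist under small changes of $(t,\varepsilon)$. Replacing them by preimages under the right branch, we can later move them as close to $p$ as we wish.

Keep $\varepsilon=0$, and let $y_n(t)$ be the $n$th preimage of $p(t)$ under the left branch. Near $t=1$, the functions $y_n$ decrease and converge in $C^1$ to the negative fixed point $y_\infty$. The function $f_t(t)-y_\infty(t)$ vanishes at $t=1$, with derivative

$$1-2\beta L+\frac1{2\alpha-1}<0.$$

So for a fixed large $n$, the function $f_t(t)-y_n(t)$ has a simple zero $t_0$ near $1$. This zero persists for small $\varepsilon$. For $t$ near $t_0$ we have $y_\infty<f_t(t)<y_1<0$, so the interval $I$ has the properties stated in §2.

Put

$$\Xi=\sum_{j\ge0}\frac1{Df_{t_0}^j(t_0)},\qquad\Sigma=\sum_{j\ge0}\frac1{D_j(t_0)}.$$

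By (3.2) and $p'(t)=1/(1-f_t'(p))$, we have $\xi_{n+1}'-p'=\Xi\cdot Df_{t_0}^{n+1}(t_0)$ at $t_0$. The zero is simple, so $\Xi\ne0$. All these data converge as $\varepsilon\to0$.

### 3.3. Stops, exits and portals

**Stops.** Let $\mu=|f'(p)|>1$, and fix a constant $C_1>1/(p(\mu-1))$. A *stop* is a pair $(t,m)$, with $t$ close to $t_0$, such that $\xi_m(t)=p(t)$, $A_m(t)\le C_1D_m(t)$, and

$$
\sum_{j=0}^m\frac1{D_j(t)}\le2\Sigma,\qquad\Big|\sum_{j=0}^m\frac1{Df_t^j(t)}\Big|\ge\frac{|\Xi|}2.\tag{3.3}
$$

We check (3.3) at the end of §3.4, inductively, for all pairs that we use. The *height* and the *window* of the stop are

$$Z=\alpha\Gamma+\log D_m(t),\qquad W=\{s:|s-t|\le\delta_1/D_m(t)\}.$$

The constant $\delta_1$ is chosen so small that Lemma 3.1 applies to $s\in W$ and $y\in[s-\delta_1/D_m,s]$, and that both sums in (3.3) vary by at most $|\Xi|/4$ over $W$.

By (3.2), $|\xi_m'|\ge|\Xi|D_m(t)/8$ on $W$. So there is a fixed open interval $\Delta\ni p$, of length less than $\delta_1/4$ and contained in $(0,t)$, such that **$\xi_m$ maps the middle half of $W$ monotonically over $\Delta$**. We now fix $u_*,q\in\Delta$.

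To *wait* is to increase $m$ while keeping $t$. Each step adds $\log\mu$ to the height and reverses the sign of $Df_t^m(t)$. It replaces $A_m/D_m$ by $(A_m/D_m+1/p)/\mu$. So the condition $A_m\le C_1D_m$ is preserved by waiting. If it fails, it is restored after $O(1+\log(A_m/D_m))$ steps.

All our windows will be nested. Thus estimates on the critical orbit made at one stop remain valid, up to fixed factors, at all later parameters.

**Exits.** Let $(t,m)$ be a stop of height $Z$, after which we wait at least a large constant number of steps. For $s$ in the later windows, $\xi_m(s)$ is much closer to $p$ than $q$ is. The map $f_s^m$ sends $[s-\delta_1/D_m,s]$, with bounded distortion, onto an interval of length at least $\delta_1/2$ ending at $\xi_m(s)$. For one of any two consecutive values of $m$, this interval contains $q(s)$.

We obtain two points $v^-(s)<0<v^+(s)$, depending continuously on $s$, with

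$$f_s^{m+1}(v^\pm)=q(s),\qquad\ell(v^\pm)=Z+O(1).$$

We call them *exits*. An exit $v$ lands on $p$ after $n=m+O(1)$ steps. Since $|\varphi'(v)|\asymp\varphi(v)/|v|$ and $\varphi(v)D_m\asymp1$, we have

$$
D_n(v)\asymp A_n(v)\asymp1/|v|,\qquad S_n(v)\lesssim|v|/\varphi(v).\tag{3.4}
$$

So a long wait provides exits at every level in its range of heights, up to $O(1)$.

**Portals.** A *portal* at a parameter $\tilde t$ is a triple $\Pi=(u,\tau,R)$ such that, with $a=D_\tau(u)/R$,

$$
f_{\tilde t}^\tau(u)=0,\qquad a\ge1,\qquad A_\tau(u)\le\eta_0a/5,\qquad G:=[u-4/a,u+4/a]\subset\Delta.
$$

It is *open* at $s$ if $|s-\tilde t|\le1/(2aS_\tau(u))$. In that case Lemma 3.1 gives $|f_s^\tau(u)|\le R$, and $f_s^\tau$ maps $G$ diffeomorphically over $[-R,R]$. On $G$ we have

$$
D_\tau\asymp aR,\qquad A_\tau\lesssim a,\qquad S_\tau\asymp S_\tau(u).\tag{3.5}
$$

The next lemma describes the basic move, which we call a *passage* through $\Pi$ to $v$.

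**Lemma 3.2.** *Let $(t,m)$ be a stop of height $Z$. Let $\Pi$ be open on its window $W$, and let $v<0$ be an exit defined on $W$ with $|v|/R$ small. Put $n=m+\tau$. There is $t'\in W$ with $\xi_m(t')\in G$ and $\xi_n(t')=v(t')$. Subject to (3.3), there is a stop $(t',m')$ with window $W'\subset W$ and height*

$$
Z+\log a+d(v)-d(R)+O(1).\tag{3.6}
$$

*For $s\in W'$ we have $\xi_n(s)/v(t')\asymp1$, $D_n\asymp e^{Z-\alpha\Gamma}aR$, $A_n\lesssim D_n/R$, and*

$$
\sum_{m<j\le m'}\frac1{D_j}\lesssim e^{\alpha\Gamma-Z}\Big(S_\tau(u)+\frac1{\varphi(v)}\Big).\tag{3.7}
$$

*Proof.* As $s$ runs over the middle half of $W$, the point $\xi_m(s)$ crosses $G$. Meanwhile the continuous function $f_s^\tau(\xi_m(s))-v(s)$ changes sign. Let $t'$ be a zero.

At $t'$, (3.5) gives $D_n\asymp D_maR$ and $A_n\lesssim D_ma$. By (3.4), when the orbit reaches $p$, both $D$ and $A$ are comparable to $D_maR/|v|$, which is much larger than $D_m$. A bounded wait gives the new stop, the height (3.6) and the inclusion $W'\subset W$.

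The sum in (3.7) is at most a constant times $D_m^{-1}\big(S_\tau(u)+|v|/(aR\varphi(v))\big)$, and $|v|\le aR$. Lemma 3.1 extends the estimates from $t'$ to $W'$. ∎

By waiting one extra step before the passage if necessary, **we always arrange that $Df_{t'}^n(t')<0$.**

Let $s\in W'$ and $F=f_s^{n+1}$. For $x>0$, put $\theta=D_n\varphi(x)/R$. Since $A_n\varphi(x)\lesssim\theta$, Lemma 3.1 applies to the orbit of $f_s(x)$ when $\theta$ is small. It gives

$$
F(x)=\xi_n(s)+D_n\varphi(x)(1+O(\theta)),\qquad F'(x)=D_n\varphi'(x)(1+O(\theta)),\tag{3.8}
$$

$$
A_{n+1}(x)\lesssim1/x,\qquad S_{n+1}(x)\lesssim x/\varphi(x).\tag{3.9}
$$

From the size of $D_n$ we also get

$$
d\big(D_n\varphi(x)\big)=d(R)+\ell(x)-Z-\log a+O(1).\tag{3.10}
$$

**Lawful itineraries.** Let $B_t$ and $B_q$ be the itineraries of $t_0$ and $q$ until they reach $p$. Let $B_u$ be the itinerary of $u_*$ before it reaches $0$. Fix a large constant $M$, greater than the lengths of $B_q$ and of $B_u\pm B_t$. Call an itinerary *lawful* if it does not contain the block

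$$-\underbrace{+\cdots+}_{M}-.$$

This block does occur in $I$: take the negative preimage of a suitable iterated preimage of $q$ under the right branch. From now on, every wait lasts more than $M$ steps, and exits are taken more than $M$ steps after the start of a wait.

### 3.4. The construction

We proceed in stages $k=0,1,2,\dots$. Stage $k$ ends with a stop $(t_k,m_k)$ of height $b_k+O(1)$. On its window, portals $\Pi_j=(u_j,\tau_j,R_j)$ are open for $-r<j\le k$. With $j^+=\max(j,0)$, they satisfy

$$
\ell(R_j)=b_{j+r}+O(1),\qquad d(R_j)=P_j+O(1)\ \text{ if }j\ge0,\tag{3.11}
$$

$$
\log a_j\le\sigma P+O(1+j^+),\qquad a_jS_{\tau_j}(u_j)\lesssim\exp(b_{j^+}-\alpha\Gamma).\tag{3.12}
$$

Choose $j_0$ large, depending on $\varepsilon$, so that (3.12) gives $\log a_j\le j^2/2$ for $j\ge j_0$. Put $h_j=\delta P_j$ for $j_0\le j<j_0+N$. Since $P$ is large, any fixed power of $j$ is negligible compared with $P_j$.

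**Stage 0.** For $-r<j\le0$, let $u_j=u_*$ at the parameter $t_0$, let $\tau_j$ be the time it takes to reach $0$, and define $R_j>0$ by $\ell(R_j)=b_{j+r}$. These radii are tiny, because $b_0-\alpha\Gamma\ge(\gamma-\alpha)P$. Also $R_j\ge R_0\asymp\rho$, by (2.3). Hence $a_j\asymp1/R_j\lesssim e^{\sigma P}$. Since $\sigma P=P-\Gamma\le b_0-\alpha\Gamma$, we obtain portals satisfying (3.11) and (3.12).

We wait until the height exceeds $b_0$ by a large constant. By (3.12), these portals are then open on the window.

**Stage $k\ge1$** has three steps.

*Step 1: the branches on $T_j$.* Let $j=k-1-r$, so that $b_{k-1}=\beta P_j$. If $j<j_0$, skip this step. Otherwise put $j'=j+N=k-2$ and

$$
g=j'^2,\qquad n_j=\Big\lceil\frac{\beta h_j}{\delta P_{j'}}\Big\rceil,\qquad H=\frac{\beta h_j}{n_j},\qquad h_{j'}=H-4g.
$$

Then $n_j\le\gamma\lambda+1$ and $H\le\delta P_{j'}$. If $n_j\ge2$, then $H>\delta P_{j'}/2$. If $n_j=1$, then $H\ge\gamma\lambda\,\delta P_{j'}/3$. In both cases $h_{j'}\in[\delta P_{j'}/3,\delta P_{j'}]$.

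Let $Z_i=\beta(P_j+j^2)+iH$. For $i=0,\dots,n_j-1$ in turn, wait until the height is $Z_i+g+O(1)$. Then make a passage through $\Pi_{j'}$ to an exit of depth $P_{j'}+h_{j'}+2g+O(1)$.

By (2.3), this exit has level in $[\alpha P_{j'},(1+2\delta)\alpha P_{j'}]$. It is provided by Step 3 of stage $j'$. By (3.6), the passage ends at a height at most $Z_i+H-g/2+O(1)<Z_{i+1}$. So the passages fit one after another, and Step 1 ends below height $(1+2\delta)b_{k-1}$.

*Step 2: an excursion.* Enumerate once and for all the open intervals $O_1,O_2,\dots\subset\Delta$ with rational endpoints. Let $(t,m)$ be the current stop. Call $O_i$ *eligible* if it contains the $1/k$-neighbourhood of a point $y$ such that:

- the $f_t$-orbit of $y$ avoids $0$ and has a lawful itinerary;
- $f_t^\tau(y)=p(t)$ for some $\tau\ge1$ with $\tau,A_\tau(y),S_\tau(y)\le k$.

If some eligible interval has not yet been served, we *serve* the one of least index, as follows.

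The current window has length $O(e^{-cP_k})$, and $1/k\le D_\tau(y)\lesssim k$. By Lemma 3.1, for every $s$ in the window, $f_s^\tau$ maps the interval $Y$ of radius $\eta_0/(2k)$ about $y$ diffeomorphically over $p(s)$. As in Lemma 3.2, there is $t'$ in the middle half of the window with $\xi_m(t')\in Y$ and $\xi_{m+\tau}(t')=p(t')$.

After waiting $O(k)$ steps we reach a stop whose window lies in the previous one, and on which $\xi_m\in O_i$. This step adds $O(k)$ to the height.

*Step 3: the next portal.* By (2.2), the height is now below $(\alpha-c)P_k$. Wait until it equals

$$
Z=b_k-(P_k-P_{k-1})-\log a_{k-1}+O(1),
$$

where the bounded term will be chosen shortly. By (3.12) and (2.2),

$$
Z\ge\Big(\gamma-1+\frac{1-\sigma}\lambda\Big)P_k-O(k)\ge(1+3\delta)\alpha P_k.
$$

So this wait provides exits at all levels in $[\alpha P_k,(1+2\delta)\alpha P_k]$, up to $O(1)$. Make a passage through $\Pi_{k-1}$ to an exit $v$ of depth $P_k+O(1)$. By (3.6), it ends at height $b_k+O(1)$. Let $t_k$ be the new parameter.

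The ratio $|v|/R_{k-1}$ is tiny. So by (3.8), the map $F=f_{t_k}^{n+1}$ has a zero $z>0$ with $D_n\varphi(z)\asymp|v|$ and $F'(z)\asymp|v|/z$. By (3.10),

$$\ell(z)=Z+\log a_{k-1}+d(v)-d(R_{k-1})+O(1).$$

In view of (3.11) and (3.1), we can choose the bounded term in $Z$ so that

$$cR_{k-r}\le z\le R_{k-r}/2.$$

Here $c$ does not depend on the constants in (3.11), since $Z$ is chosen using the actual values of $R_{k-1}$ and $R_{k-r}$.

Let $u_k\in G_{k-r}$ be the point sent to $z$ by $f_{t_k}^{\tau_{k-r}}$, and put $\tau_k=\tau_{k-r}+n+1$. Then $f_{t_k}^{\tau_k}(u_k)=0$. By (3.5) and (3.9),

$$
D_{\tau_k}(u_k)\asymp a_{k-r}|v|,\qquad A_{\tau_k}(u_k)\lesssim a_{k-r},\qquad a_{k-r}S_{\tau_k}(u_k)\lesssim a_{k-r}S_{\tau_{k-r}}(u_{k-r})+\frac1{\varphi(z)}.
$$

Put $a_k=C_2a_{k-r}$ for a large constant $C_2\ge4$, and $R_k=D_{\tau_k}(u_k)/a_k\asymp|v|$. Since $|u_k-u_{k-r}|\le3/a_{k-r}$, we have $G_k\subset G_{k-r}$. Thus $\Pi_k$ is a portal, and (3.11) and the first bound in (3.12) hold.

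In the last displayed estimate, $1/\varphi(z)\asymp\exp(b_k-\alpha\Gamma)$, and the other term is smaller by a factor $O(e^{-cP})$. So the second bound in (3.12) holds with a constant independent of $k$. A bounded wait makes $\Pi_k$ open on the window. This ends stage $k$.

**Verification of (3.3).** We bound the contribution of each part of stage $k$ to $\sum 1/D_j$.

- In Step 1, the height is at least $b_{k-1}$, and both terms in the bracket of (3.7) are $O(\exp(b_{k-2}-\alpha\Gamma))$.
- In Step 3, the height is at least $(1+3\delta)\alpha P_k$, and both terms are $O(\exp(\alpha P_k-\alpha\Gamma))$.
- The excursion and the waits contribute $O(k\exp(\alpha\Gamma-b_{k-1}))$.

The number of passages in a stage is bounded. Hence, at all later parameters,

$$
\sum_{m_{k-1}<j\le m_k}\frac1{D_j}\lesssim e^{-cP_k},\tag{3.13}
$$

and the same bound holds at the intermediate stops of the stage. The sum of these bounds over $k$ tends to zero as $P\to\infty$.

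All parameters used lie in the window of $(t_0,m_0)$. There the two sums over $j\le m_0$ are within $|\Xi|/4+o(1)$ of $\Sigma$ and $\Xi$. So (3.3) holds at every stop, and the induction is complete.

The windows shrink to a single parameter $t$. We put $f=f_t$.

### 3.5. Proof of Lemma A

Part (a) follows from the definition of $h_{j'}$. Consider the $i$th passage of Step 1, made at height $Z=Z_i+g+O(1)$, and the associated map $F=f^{n+1}$. Write $a=a_{j'}$. Consider the points $x>0$ with

$$g/2\le\ell(x)-Z-\log a\le h_{j'}+3g/2.$$

By (3.10), both $\theta$ and $|\xi_n|/(D_n\varphi(x))$ are $O(e^{-g/2})$ at these points. By (3.8), $F$ maps them diffeomorphically over $T_{j'}$.

On the preimage of $T_{j'}$, the same two quantities are $O(e^{-g})$. This preimage has levels in $[Z_i+g,Z_{i+1}-g]$, because $0\le\log a\le g/2$. By (2.3), the $n_j$ preimages are disjoint subintervals of $T_j$. On them,

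$$
\frac{xF'(x)}{F(x)}=\frac{x\varphi'(x)}{\varphi(x)}\big(1+O(e^{-g})\big),\qquad\frac{x\varphi'(x)}{\varphi(x)}=\beta+O\big((x/\rho)^\beta\big).
$$

This gives (b).

For (c), let $1\le i\le n$. By Lemma 3.1, $f^i(x)/\xi_{i-1}\asymp1$. Using (3.1) and $D_i\ge1/(2\Sigma)$, we get

$$
\varphi(f^i(x))\asymp|\xi_{i-1}|\frac{D_i}{D_{i-1}}\gtrsim\frac1{A_n}.
$$

On the other hand, $\varphi(x)\lesssim\theta/A_n$, and $\theta$ is small. ∎

### 3.6. Proof of Lemma B

By construction, the orbit of $t$ avoids $0$ and contains points comparable to exits of arbitrarily large depth. The exits accumulate at $0$ and land on $p$ without passing through $0$.

By Lemma 3.1, the itineraries in the construction do not change at later parameters. They are built by the following rules.

- The itinerary of an exit consists of its sign, an initial segment of the itinerary of $t$ ending inside a wait, and $B_q$.
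- The itinerary of $\Pi_k$ consists of that of $\Pi_{k-r}$, a plus sign, and an initial segment of the itinerary of $t$ ending with the itinerary of $\Pi_{k-1}$.

By induction, the itinerary of every portal begins and ends with $B_u$. Moreover, the itinerary of $t$ consists of $B_t$ followed by blocks of three kinds: $B_u\pm B_t$, $B_q$, and itineraries of excursions. Consecutive blocks are separated by more than $M$ plus signs.

The forbidden block would therefore have to lie within one of these blocks. The excursions are lawful and the other blocks are too short, so the itinerary of $t$ is lawful. Thus the critical orbit avoids the non-empty open set of points whose itinerary begins with the forbidden block, and $\Lambda\ne I$.

Next, let $y\in\Delta$ land on $p$ without passing through $0$, with a lawful itinerary. Such a point persists for nearby parameters. Hence every $O_i\ni y$ is eligible at all large stages, and is eventually served. So the critical orbit enters every such $O_i$, and $y\in\Lambda$.

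Now let $x\in K_j$. Each $T_{j+nN}$ contains an exit $v^+$, taken in the wait before the first passage of Step 1, at height $Z_0+g/2+O(1)$. Pull it back along the first $n$ branches of $F$ followed by $x$, to get $x_n\in T_j$. By Lemma A(b),

$$|d(x_n)-d(x)|\lesssim\beta^{-n}h_{j+nN}\to0,$$

because $\lambda^N<\beta$.

Since $T_j\subset(0,R_j)$, the point $x_n$ is the image of some $y_n\in G_j\subset\Delta$ under $f^{\tau_j}$. The orbit of $y_n$ lands on $p$. Each branch of $F$ has as itinerary a plus sign followed by an initial segment of the itinerary of $t$ ending in $B_u$. So the itinerary of $y_n$ has the block structure described above and is lawful. Therefore $y_n\in\Lambda$, then $x_n\in\Lambda$, and finally $x\in\Lambda$. ∎

### 3.7. Proof of Lemma C

Here constants may depend on $\varepsilon$. By (3.13),

$$
\log|Df^n(t)|\ge cP_k-C\qquad(m_{k-1}<n\le m_k).\tag{3.14}
$$

The long wait in Step 3 gives $m_k\ge cP_k$.

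Let the *weight* of an orbit segment be either its length or its number of minus signs. Let $w_k$ be the weight of the critical orbit up to time $m_k$, and put $V_k=w_0+\dots+w_k$.

The portal $\Pi_k$ has weight at most $V_k+C$. An exit has weight at most $C$ plus the weight of the critical orbit up to the stop at which it is taken. Put $U_k=P_k$ for lengths and $U_k=k$ for minus signs. The weight accumulated before the passage in Step 3 of stage $k$ is

$$w'\le w_{k-1}+2(\gamma\lambda+1)V_{k-2}+O(U_k).$$

Also $w_k\le2w'+V_{k-1}+C$. Hence

$$
V_k\le4V_{k-1}+4(\gamma\lambda+1)V_{k-2}+O(U_k).
$$

So $m_k$ grows at most exponentially in $k$. With (3.14), this proves the first assertion.

In Case 2 we have $\lambda\ge4\gamma+5$, so $\lambda^2>4\lambda+4(\gamma\lambda+1)$. The homogeneous recursion therefore grows at an exponential rate less than $\lambda$. It follows that $m_k=O(P_k)$, and that the number of minus signs up to time $m_k$ is $o(P_k)$. Together with (3.14) and $m_{k-1}\ge cP_k$, this proves the remaining assertions. ∎

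## 4. Proof of Theorem 2

Take $N=1$ and the constants of Case 1. Fix $\beta_1$ with $1<\beta_1<\min(\beta,\sqrt\lambda)$. Define $T_j$ for $j\ge j_0$ as before, but with $h_j=\sqrt{P_j}$.

In the right branch of $\varphi$, replace $x^\beta$ by $\exp(-\psi(u))$, where $u=\log(1/x)$. We choose $\psi$ smooth, with all derivatives of positive order bounded, so that:

- $\beta_1\le\psi'\le\beta$;
- $\psi'=\beta_1$ on the $u$-intervals corresponding to the $T_j$;
- $\psi'=\beta$ outside a bounded neighbourhood of these intervals, and $\psi(u)=\beta u$ before the first such neighbourhood;
- $\psi''$ and $\psi'''$ are small.

The Schwarzian derivative of $x\mapsto\exp(-\psi(\log(1/x)))$ is

$$x^{-2}\Big(\frac{1-\psi'^2}2+S\psi\Big)<0.$$

The bounds (3.1) still hold, and $\psi(u)=\beta u+O(\sqrt u)$. Thus $\varphi(x)=x^{\beta+o(1)}$ and $\varphi^{(i)}(x)=O(\varphi(x)/x^i)$ as $x\downarrow0$. This gives the stated local form and smoothness. The orbits in §3.2 do not meet the modified region.

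For $k>r$, redefine $b_k$ as the level of the positive point of depth $P_{k-r}$. This changes $b_k$ by $O(\sqrt{P_k})$. Outside Step 1, the inequalities between the heights of different steps had room $cP_k$, so they are unaffected. We repeat the construction of §3.4, omitting Step 2 and replacing Step 1 by a single passage.

For $j=k-1-r\ge j_0$, the interval $T_j$ has levels from $Y$ to $Y+\beta_1h_j+O(1)$, where $Y=b_{k-1}+\beta j^2+O(1)$. Wait until the height is

$$Z=Y-\log a_{j+1}-(j+1)^2-j+O(1).$$

Since $\beta>1$, (3.12) shows that $Z-b_{k-1}$ is large if $j_0$ is large. Make a passage through $\Pi_{j+1}$ to an exit of depth $P_{j+1}+h_{j+1}+2(j+1)^2+O(1)$. It ends at height $b_{k-1}+O(\sqrt{P_k})$, so Step 3 and (3.13) hold as before.

By (3.8) and (3.10), the associated iterate $F$ is a diffeomorphism on $T_j$. The depths of $F(T_j)$ lie within $O(1)$ of the interval

$$P_{j+1}+(j+1)^2+j+[0,\beta_1h_j].$$

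Since $h_{j+1}=\sqrt\lambda\,h_j$ and $\beta_1<\sqrt\lambda$, we get $F(T_j)\subset T_{j+1}$.

Therefore $T_{j_0}$ is a homterval, and the orbit of each of its points accumulates at $0$. The critical orbit never returns to $0$, so none of these orbits converges to a cycle. If two iterates of a homterval intersect, then all its points converge to cycles. Hence the iterates of $T_{j_0}$ are pairwise disjoint, and $T_{j_0}$ is a wandering interval. ∎
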